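\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ls}{\mathsf{L}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\Pf}{\mathfrak{P}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\av}{\mathbf{a}}
\newcommand{\bv}{\mathbf{b}}
\newcommand{\alg}[1]{\langle #1\rangle}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
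\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{example}[definition]{Example}

\begin{document}

\title{The Weak Leopoldt Conjecture for Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a number field $K$, and let $\ell$ be a prime. We prove the weak Leopoldt conjecture for $A$ over the cyclotomic $\Zb_\ell$-extension of $K$. We also show that the Bloch--Kato Selmer groups attached to $L(A,2)$ and $L(A,0)$ have the predicted dimensions. No hypothesis of automorphy, and none on the reduction of $A$, is needed. The proof passes through the index maps along the curves of an arithmetic surface. A non-zero Selmer class would force an unexpected reciprocity law among them, and we exclude this by testing the law on pairs of random curves which meet only in points of small norm.
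\end{abstract}

\maketitle

\section{Introduction}
Let $A$ be an abelian variety over a number field $K$, e.g. an elliptic curve or a Jacobian, and let $\ell$ be a prime. Put $V=H^1(A_{\overline K},\Qb_\ell)$, so that $V(1)$ is isomorphic to the rational Tate module. Let $S$ be a finite set of places containing those above $\ell\infty$ and those of bad reduction, and write $G_S(K)$ for the Galois group of the maximal extension unramified outside $S$. Denote by $K_r$ the layers of the cyclotomic $\Zb_\ell$-extension $K_\infty/K$. The \emph{weak Leopoldt conjecture} for $A$ asserts that
\begin{equation}\label{wl}
 \dim H^2(G_S(K_r),V(1))\quad\text{is bounded as } r\to\infty.
\end{equation}
For odd $\ell$ this is equivalent to $H^2(G_S(K_\infty),A[\ell^\infty])=0$, and to the fine Selmer group being cotorsion over the Iwasawa algebra. It is a standing hypothesis in Iwasawa theory, see \cite{Gr,PR,CS}. Kato \cite{Ka04} proved it for quotients of modular Jacobians over abelian number fields. The other cases known to us also use an Euler system, or start from a Selmer group over $K$ that is already known to be small.

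Behind \eqref{wl} stands the conjecture of Bloch and Kato \cite{BK}, which expresses the dimensions of Selmer groups as orders of vanishing. The Euler product for $L(A,s)$ converges at $s=2$, and the expected functional equation then fixes the order at $s=0$. At these two points the prediction is
\begin{equation}\label{bk}
 H^1_f(K,V)=0,\qquad \dim H^1_f(K,V(2))=[K:\Qb]\dim A.
\end{equation}
We prove \eqref{bk} and \eqref{wl} for all $A$, $K$ and $\ell$ (Theorems \ref{thm:bk} and \ref{thm:wl}). As consequences, the vanishing of $H^2(G_S(K),V(j))$ conjectured by Jannsen \cite{Ja} holds for all but finitely many $j$, and
\[
 \rk A(K_r)\le [K_r:\Qb]\dim A+O(1).
\]
We do not determine the exceptional $j$, and we obtain nothing about $\mu$-invariants or about $H^i$ for $i\ge2$.

Our route leads through $K$-theory. For a local field $F'$ with residue field $k$, Braunling, Groechenig and Wolfson describe the boundary map of the localization sequence as an index map $B\GL(F')\to BK(k)$, built from lattices \cite{BGW1,BGW2}, and they use it to prove reciprocity laws \cite{BGW3}. In degree two the boundary map is the tame symbol. An arithmetic surface $X$ has one such map for each curve on it, and two kinds of relations among them are classical, those of Weil and of Parshin. By Kato's Hasse principle \cite{Ka86}, a failure of \eqref{bk} would force a further relation with values in a field of characteristic zero. Our tool is the statement that there is none (Theorem \ref{thm:laws}), which we prove in full. It is a dual form, for regular models, of Bloch's conjecture on $SK_1$ of curves \cite{Bl}. The model for the deduction is Tate's use of Garland's finiteness theorem for $K_2$ of number fields \cite{Ga71,Ta}.

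The method follows an analogy with the number field sieve \cite{LL}. A symbol $\{s,t\}$ relates the curves $s=0$ and $t=0$ at the points where they meet. Earlier constructions of symbols with controlled boundary, such as \cite{DJZ,LJ}, use curves with special functions. We take $s$ and $t$ at random, with $t$ much larger than $s$, and keep the pairs which meet only in points of small norm. This gives a linear system with far more equations than unknowns. Its terms are almost pairwise independent, so that a variance computation, in the spirit of Garland's method \cite{Ga73}, determines its real solutions. We carry this out in Subsection \ref{sub:random}, classify reciprocity laws in Subsection \ref{sub:laws}, and pass to Galois cohomology in Subsection \ref{sub:compare}. The counting is done in the Appendix. It combines Linnik's power trick, as used by Duke and Kowalski \cite{DK}, with a second moment over coefficients like that of Skorobogatov and Sofos \cite{SS}.

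\section{Preliminaries}\label{sec:prelim}
Except in Subsection \ref{sub:compare}, the field $K$ is totally imaginary. We fix a smooth projective geometrically connected curve $C/K$ of genus $g$, with function field $F$, and a regular projective flat model $X$ over $\Oc_K$. We write $\Sigma$ for the disjoint union of the Riemann surfaces $C(K_v)$, $v\mid\infty$.
\medskip

\paragraph{\bf Arithmetic Surfaces}
A \emph{curve} on $X$ is an integral closed subscheme $D$ of dimension one. It is \emph{horizontal} if $k(D)$ is a number field, and \emph{vertical} otherwise. A divisor is horizontal if all its components are. The zero scheme of a section $s$ of a line bundle is denoted by $X_s$. The Picard group of a scheme finite over $\Zb$ is finite and depends only on the reduced scheme. We use this as in Moret-Bailly's work \cite{MB}.

\begin{lemma}\label{lem:hor}\mbox{}
\begin{enumerate}
\item[(a)] Let $Z\subset X$ be a closed subscheme finite over $\Zb$. Every ample line bundle has a power with a section whose divisor is horizontal and disjoint from $Z$.
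\item[(b)] For an effective horizontal divisor $D$ there are $f\in F^\times$ and $k\ge1$ with $\dv f=kD+D'$, where $D'$ is horizontal and disjoint from $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
After adding a horizontal curve and finitely many closed points, $Z$ meets every vertical curve. A suitable high power of the bundle is trivial on $Z$, and the trivialization lifts to $X$. This proves (a). For (b), choose $\mathcal M$ with $\mathcal M$ and $\mathcal M(D)$ ample, apply (a) to both with a common exponent, and take the ratio.
\end{proof}

\paragraph{\bf Reciprocity Laws}
The tame symbols $T_D\{f,f'\}=\pm f'^{\,v_D(f)}/f^{v_D(f')}$ form the first map of the complex
\begin{equation}\label{gersten}
 K_2(F)\xrightarrow{\ T\ }\bigoplus_D k(D)^\times\xrightarrow{\ \dv\ }Z_0(X).
\end{equation}
We denote its middle homology by $SK_1(X)$, and use the same notation for open subschemes. The norms from the horizontal curves induce a map $\Nm\colon SK_1(X)\to\Oc_K^\times$.

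\begin{definition}
A \emph{reciprocity law} is a family $\lambda$ of homomorphisms $\lambda_D\colon k(D)^\times\to\Rb$ such that $\sum_D\lambda_D\circ T_D=0$.
\end{definition}

\begin{example}
A homomorphism $c\colon K^\times\to\Rb$ gives the \emph{Weil law} which is $c\circ\Nm$ on horizontal curves and $0$ on vertical ones. A homomorphism $c\colon Z_0(X)\to\Rb$ gives the \emph{Parshin law} $c\circ\dv$.
\end{example}

If $D$ is horizontal, Dirichlet's unit theorem lets us write
\begin{equation}\label{dirichlet}
 \lambda_D(b)=\sum_{\Pf}\phi_\Pf\, v_\Pf(b)+\sum_\sigma\phi_\sigma\log|b(\sigma)|
\end{equation}
with real coefficients. Here $\Pf$ runs over the primes of $k(D)$, and $\sigma$ over the points of $D$ on $\Sigma$.
\medskip

\paragraph{\bf Galois and Motivic Cohomology}
Let $V'$ be a Tate twist of $V$. For a finite place $v$, the subspace $H^1_f(K_v,V')$ of \cite[\S3]{BK} has dimension $\dim H^0(K_v,V')$, plus $\dim D_{\mathrm{dR}}(V')/\mathrm{Fil}^0$ if $v\mid\ell$. We let $\Sha^i(V')$ be the kernel of $H^i(G_S(K),V')\to\bigoplus_{v\in S}H^i(K_v,V')$. A polarization gives $V^*(1)\cong V(2)$, so $\Sha^1(V)$ is dual to $\Sha^2(V(2))$ by Poitou--Tate duality. We also need the following results.

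\begin{theorem}\label{thm:cited}
Let $U\subset X$ be the preimage of $\Spec\Oc_{K,S}$, and suppose that $U$ is smooth over $\Oc_{K,S}$. Let $q$ be a power of $\ell$.
\begin{enumerate}
\item[(a)] (\cite{Le,Ge,MS}) The homology groups of \eqref{gersten} for $U$ are the motivic cohomology groups $H^i(U,\Zb(2))$, $i=2,3,4$. The sequence
\[
 0\to H^3(U,\Zb/q(2))\to H^3_{\mathrm{\acute et}}(U,\mu_q^{\otimes2})\to H^3(F,\mu_q^{\otimes2})
\]
is exact.
\item[(b)] (\cite{Bl,KS}) The group $H^4(U,\Zb(2))=CH_0(U)$ is finite.
\item[(c)] (\cite[Theorem 0.8]{Ka86}) The map $H^3(F,\mu_q^{\otimes2})\to\prod_vH^3(K_v(C),\mu_q^{\otimes2})$ is injective.
\item[(d)] (\cite[\S1]{Ka86}) For a vertical curve $D$ over $v$, also when $v\mid\ell$, there is a residue map from $H^3(K_v(C),\mu_q^{\otimes2})$ to $\operatorname{Br}(k(D))[q]$. It sends $\chi\cup\xi$ to $\pm\chi\cup T_D\xi$, for $\xi\in K_2(F)$ and unramified $\chi\in H^1(K_v,\Zb/q)$.
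\end{enumerate}
\end{theorem}

\paragraph{\bf Ultraproducts}
A sequence of finite probability spaces has an ultraproduct, which carries the Loeb measure (see e.g. \c{}\cite{ES}). A sequence of real functions defines an \emph{internal} function with values in the ultrapower ${}^*\Rb$. For internal variables $s,y,\dots$ we write $\alg{s,y,\dots}$ for the completed $\sigma$-algebra generated by the internal sets which depend only on them. Every $\alg{s}$-measurable real function is almost surely (a.s.) the standard part of an internal function of $s$. For bounded internal functions, standard parts commute with conditional expectation given $s$. Note that $\alg s\vee\alg t$ is in general much smaller than $\alg{s,t}$.

\section{The Weak Leopoldt Conjecture for Abelian Varieties}
\subsection{A Random System of Symbols}\label{sub:random}
Fix a reduced effective horizontal divisor $Z$ and a unit $a\in\Oc(Z)^\times$. By Lemma \ref{lem:hor} and Serre vanishing we can choose
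\begin{itemize}
\item a very ample $\Lc$ of degree $d\ge2g+5$ on $C$, with $H^1(X,\Lc^k)=0$ for $k\ge1$, and a section $e$ of $\Lc$ with $X_e$ horizontal and disjoint from $Z$;
\item an integer $n\ge3$ such that $\Lc^k(-Z)$ has degree $\ge2g+3$ and vanishing $H^1$ for $k\ge n-2$, and sections $t_0=t_1,t_2$ of $\Lc^n$ without zeros on $Z\sqcup X_e$, with $t_2=at_1$ on $Z$.
\end{itemize}
Put $\delta=d[K:\Qb]$, $Z_0=\emptyset$ and $Z_1=Z_2=Z$. We write $\Gamma$ for global sections over $X$. These form lattices in the spaces of holomorphic sections over $\Sigma$, on which we fix hermitian norms.

\subsubsection{Split Tuples}
Let $m\ge5$ be a large fixed integer, and let $B\to\infty$. Put $Y=B^{1/100}$ and define $B'$ by $(B^nB')^\delta=Y^{3m/2}$. Let $W=\prod_{p\le w}p$, where $w\to\infty$ slowly with $B$.

Let $\Sc$ be the set of $s\in e+W\Gamma(\Lc)$ with $\|s\|\le B$, with the uniform distribution. Let $\Tc_j$ be the coset $t_j+W\Gamma(\Lc^n(-Z_j))$, where $t$ has probability proportional to $\varpi((t-t_j)/B')$. Here $\varpi\ge0$ is a fixed smooth function which is positive exactly on the open unit ball. Let $\Tc$ be the disjoint union of $\Tc_0,\Tc_1,\Tc_2$, each with mass $1/3$.

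Let $\Yc$ be the set of closed points $y\notin Z$ whose residue field has prime order $p(y)\in(Y,Y^2]$. Put
\[
 x(y)=\log p(y)/\log Y,\qquad \mu(y)=x(y)/p(y)^2.
\]
By Weil's bound and the prime ideal theorem, $x_*\mu$ tends to Lebesgue measure on $[1,2]$. We abbreviate $p(y_i),x(y_i)$ to $p_i,x_i$. Our linear systems separate four points on every smooth fibre. So for $k\le4$ distinct points of $\Yc$, counting lattice points gives
\begin{equation}\label{four}
 \Pb\big(s(y_1)=\dots=s(y_k)=0\big)=(1+O(B^{-1/2}))/(p_1\cdots p_k),
\end{equation}
and likewise for $t\in\Tc_j$.

\begin{definition}
A \emph{split tuple} is an element $(s,t,y_1,\dots,y_m)$ of $\Sc\times\Tc\times\Yc^m$ such that $X_s$ is a horizontal curve, \'etale over $\Oc_K$ at each $y_i$, and the Cartier divisor of $t$ on $X_s$ is $y_1+\dots+y_m$.
\end{definition}

We compare split tuples with the following measure $\nu$ on quadruples $(s,t,y_1,y_2)$. Draw $y_1\ne y_2$ from $\mu\otimes\mu$. Then draw $s$ and $t$ independently, each conditioned to vanish at $y_1$ and $y_2$. Let $\rho_k$ be the $k$-fold convolution of $1_{[1,2]}$. The function
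\[
 \kappa(x_1,x_2)=\rho_{m-2}(\tfrac{3m}2-x_1-x_2)/\rho_m(\tfrac{3m}2)
\]
is continuous and positive on $[1,2]^2$. It is the density of $(x_1,x_2)$ for the uniform measure on the slice $\Delta=\{x\in[1,2]^m:\sum x_i=3m/2\}$. The next result is proved in the Appendix.

\begin{proposition}\label{prop:count}
If $m$ is large enough and $w$ grows slowly enough, there are probability measures on the split tuples, symmetric in the $y_i$, such that
\[
 \Eb\big[\Theta(s,y_1,y_2)\,\Theta'(t,y_1,y_2)\big]=\int\Theta\,\Theta'\,\kappa(x_1,x_2)\,d\nu+o(1)
\]
uniformly in functions $\Theta,\Theta'$ with values in $[0,1]$.
\end{proposition}

\subsubsection{Independence}
We pass to the ultraproduct of these probability spaces, and put
\[
 \Gc=\alg s\vee\alg t,\qquad \Fc_i=\alg{s,y_i}\vee\alg{t,y_i}.
\]
In statements about the Loeb measure, $x_i$ stands for its standard part.

\begin{lemma}\label{lem:indep}
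The following statements hold, also with $s,t$ exchanged and the indices permuted.
\begin{enumerate}
\item[(a)] $\alg t$ is independent of $\alg{s,y_1,y_2}$, and carries the Loeb measure of $\Tc$. The pair $(x_1,x_2)$ has density $\kappa$.
\item[(b)] $\alg{t,y_1}$ and $\alg{s,y_1,y_2}$ are conditionally independent given $\alg{y_1}$.
\item[(c)] Let $f$ be bounded and $\alg{s,y_2}$-measurable, and let $\bar f(s,x_2)$ be its expectation given $\alg s$ and $x_2$. Then
\[
 \Eb[f\mid\Fc_1]=\int_1^2\bar f(s,x)\kappa(x_1,x)\,dx\Big/\int_1^2\kappa(x_1,x)\,dx.
\]
In particular $\Eb[f\mid\Fc_1]\le C_0\,\Eb[f\mid\alg s]$ for $f\ge0$, with $C_0$ depending only on $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $|\vartheta|\le1$ be a function on $\Yc$. By \eqref{four}, the sum $\sum_y\mu(y)\vartheta(y)(p(y)1_{t(y)=0}-1)$ has second moment $o(1)$, whether or not $t$ is conditioned to vanish at a given $y_1$. Multiply it by a bounded function of $t$ and average. As $\vartheta$ is arbitrary, the further condition $t(y)=0$ changes the mean of that function by $o(1)$, on average over $y$. The same holds for $s$. This gives the independence assertions of (a) and (b) for the Loeb measure of $\nu$.

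By Proposition \ref{prop:count}, our measure equals $\kappa\nu$ on $\alg{s,y_1,y_2}\vee\alg{t,y_1,y_2}$. Since $\kappa$ is $\alg{y_1,y_2}$-measurable, (a) and (b) follow. By (b) we have $\Eb[f\mid\Fc_1]=\Eb[f\mid\alg{s,y_1}]$. Under $\nu$, the points $y_1,y_2$ are conditionally independent given $s$, up to $o(1)$ in total variation, by \eqref{four}. Bayes' rule now gives (c).
\end{proof}

\begin{lemma}\label{lem:var}
Let $\phi(s,y)$, $\psi(t,y)$ be internal functions which are a.s. bounded on sets $\Sc'\in\alg s$, $\Tc'\in\alg t$ of positive measure. Write $\phi_i,\psi_i$ for their standard parts at $y_i$. If $\sum_i(\phi_i-\psi_i)$ is $\Gc$-measurable on $\Sc'\cap\Tc'$, then there are bounded measurable functions with
\[
 \phi_1=\gamma(y_1)+c_1(s)+c_2(s)x_1\ \text{ on }\Sc',\qquad
 \psi_1=\gamma(y_1)+c_3(t)+c_4(t)x_1\ \text{ on }\Tc'.
\]
If $\psi_1=0$ we may take $\gamma=0$.
\end{lemma}
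\begin{proof}
Condition on $\Sc'\cap\Tc'$. This preserves the independence assertions of Lemma \ref{lem:indep}. With the notation of part (c), put $h(x)=\bar\phi(s,x)-\bar\psi(t,x)$ and $R_i=\phi_i-\psi_i-h(x_i)$. Then $\Eb[R_i\vartheta(x_i)\mid\Fc_j]=0$ for $j\ne i$ and bounded $\vartheta$. Hence the $R_i$ are orthogonal to each other, to every $h(x_j)$, and to all bounded $\Gc$-measurable functions. Taking the inner product of $\sum(\phi_i-\psi_i)$ with $R_j$ shows that $R_j=0$.

Thus $\sum h(x_i)$ has conditional variance zero given $\Gc$. This variance involves only the laws of the pairs $(x_i,x_j)$, so we may compute it on $\Delta$. It follows that $h(x_1)+h(x_2)$ is almost everywhere a function of $x_1+x_2$. Differentiating in the sense of distributions, $h$ is affine. We obtain $\phi_1-\psi_1=c+c'x_1$ with bounded $\Gc$-measurable $c,c'$. Conditioning on $\alg{s,y_1}$ gives the first formula, with $\gamma=\Eb[\psi_1\mid\alg{y_1}]$. Conditioning on $\alg{t,y_1}$ then gives the second.
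\end{proof}

\subsubsection{The Linear System}
The standard parts $\hat s$ of $s/B$ and $\hat t$ of $t/B'$ are independent. They have positive densities on the open unit balls of $H^0(\Sigma,\Lc)$ and, on $\Tc_j$, of $H^0(\Sigma,\Lc^n(-Z_j))$. So a.s. their zeros are simple, and distinct from each other and from the zeros of $e$. Also the $p_i$ are a.s. distinct. Then $X_s\cap X_t$ is reduced, so $X_t$ is regular at $y_i$ with uniformizer $s$. Moreover $X_t$ is horizontal. Indeed, a vertical component would meet the ample curve $X_s$, hence be a smooth fibre over some $p_i$, and so meet $X_s$ in $d>1$ points.

Order the zeros $\sigma$ of each $s$ and the zeros $\tau$ of each $t$ on $\Sigma$, and put
\[
 \av=\Big(1,\big(\log\big|\tfrac{t}{B'e^n}(\sigma)\big|\big)_\sigma\Big),\qquad
 \bv=\Big(1,\big(\log\big|\tfrac{s}{Be}(\tau)\big|\big)_\tau\Big).
\]
These vectors are a.s. finite. Their standard parts are $\Gc$-measurable, and we denote them by the same letters. We index the first coordinate by $0$.

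\begin{definition}
A \emph{solution} consists of internal functions $\phi(s,y),\psi(t,y)$ and internal vectors $\alpha(s),\beta(t)$ such that a.s.
\begin{equation}\label{system}
 \sum_{i=1}^m\big(\phi(s,y_i)-\psi(t,y_i)\big)+\alpha(s)\cdot\av-\beta(t)\cdot\bv=0.
\end{equation}
It is \emph{trivial} if it is a sum of solutions of the following types, with internal coefficients.
\begin{enumerate}
\item[(T1)] $\phi=\psi=\gamma(y)$ and $\alpha=\beta=0$.
\item[(T2)] $\phi=c(s)+c'(s)x(y)$, $\alpha_\sigma=-2c'(s)/\log Y$ and $\psi=\beta=0$, with $\alpha_0(s)$ dictated by the product formula on $X_s$. Or the same with $s,t$ exchanged.
\item[(T3)] $\phi=\psi=0$, and $\alpha_\sigma=\beta_\tau=c_v$ for $\sigma,\tau\in C(K_v)$, with $\alpha_0(s),\beta_0(t)$ dictated, up to a common constant, by Weil reciprocity on $\Sigma$.
\end{enumerate}
\end{definition}
In (T2) and (T3), the coordinates $\alpha_0,\beta_0$ are a.s. finite if the coefficients are. In (T3) they are combinations of $\log\|s/B\|$ and $\log\|t/B'\|$ at the zeros of $e$.

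\begin{example}\label{ex:law}
A reciprocity law $\lambda$ gives a solution. Apply it to $\{s/e,t/e^n\}$ and use \eqref{dirichlet} on the components of $X_s$ and $X_t$. Take for $\phi,\psi$ the coefficients at the points $y$, and for $\alpha_\sigma,\beta_\tau$ the archimedean coefficients. The tame symbols along $X_e$ are powers of $\pm t/s^n$. So each remaining term depends on $s$ alone or on $t$ alone, and can be put into $\alpha_0$ or $\beta_0$.
\end{example}

For fixed generic $\hat t$, consider the following functions of $\hat s$: the coordinates of $\bv$, the logarithmic derivatives of $\hat s/e$ at the points $\tau$, and their conjugates. They are \emph{linearly independent on every set of positive measure}. Indeed, they are real analytic on the connected complement of the distinct hyperplanes $\zeta=\hat s(\tau)=0$. At a general point of one hyperplane, three of them behave like $\log|\zeta|$, $1/\zeta$, $1/\bar\zeta$, and the others are bounded. The same argument applies to the coordinates of $\av$ as functions of $\hat t$.

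\begin{lemma}\label{lem:arch}
Let $\alpha$ and $\beta$ be real vectors, measurable for $\alg s$ and $\alg t$ respectively, with $\alpha\cdot\av=\beta\cdot\bv$ a.s. Then $(\alpha,\beta)$ is a.s. the standard part of a solution of type (T3).
\end{lemma}
\begin{proof}
By Fubini's theorem there are samples $(\hat s_k,\alpha_k)$, with the $\hat s_k$ dense in the ball, such that the equation holds for all $k$ and almost all $t\in\Tc_0$. Let $\Omega$ be the set of $\hat t$ in the open unit ball of $H^0(\Sigma,\Lc^n)$ whose zeros are simple and off $X_e$. Near any point of $\Omega$, finitely many of these equations determine $\beta$ by Cramer's rule. So on $\Tc_0$ the coordinate $\beta_0$ is a.s. a real analytic function on $\Omega$, and $\beta_\tau$ is one on the space of pairs $(\hat t,\tau)$.

The functions $\alpha_k\cdot\av$ and the coordinates of $\bv$ are pluriharmonic in $\hat t$. Apply $\partial\bar\partial$ to $\beta\cdot\bv$, and use linear independence in $\hat s_k$. The coefficient of the conjugate logarithmic derivative at $\tau$ gives $\partial\beta_\tau\wedge d\bar\tau=0$. Since $d\tau\neq0$ and $\beta_\tau$ is real, $\beta_\tau$ is locally constant. The pairs $(\hat t,\tau)$ with $\tau\in C(K_v)$ form the complement of a proper analytic subset in a ball bundle over $C(K_v)$. So $\beta_\tau=c_v$, and after subtracting a solution of type (T3) we have $\alpha\cdot\av=\beta_0(\hat t)$ on $\Tc_0$.

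Compare two independent samples of $s$. Their zeros are disjoint, so linear independence in $\hat t$ gives $\alpha=(c,0,\dots,0)$ for a constant $c$. Linear independence in $\hat s$ then gives $\beta=(c,0,\dots,0)$ on all of $\Tc$.
\end{proof}

\subsubsection{Rigidity of the Linear System}
Nothing is known about the size of a solution. Before taking standard parts, we must show that one scale controls almost all of it. Let $\mathcal E_R\in\Gc$ be the event $|\av|,|\bv|\le R$.

\begin{lemma}\label{lem:bound}
Let a solution have $\psi,\beta$ a.s. bounded on a set $\Tc'\in\alg t$ of positive measure. After subtracting a solution of type (T2) with $\psi=\beta=0$, both $|\phi(s,y_1)|$ and $|\alpha|$ are a.s. bounded by a finite $\alg s$-measurable function. The same holds with $s,t$ exchanged.
\end{lemma}
\begin{proof}
For each $s$ let $M(s)\ge1$ be the least number such that, after such a subtraction,
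\[
 |\alpha(s)|\le M(s),\qquad \Pb\big(|\phi(s,y_1)|>M(s)\bigm| s\big)\le1/(mC_0).
\]
Make these subtractions. For a large constant $C_R$, consider the event
\[
 \{|\phi(s,y_1)|>C_RM(s)\}\cap\Tc'\cap\mathcal E_R\in\Fc_1.
\]
On it, \eqref{system} forces $|\phi(s,y_i)|>M(s)$ for some $i\ge2$. By Lemma \ref{lem:indep}(c) this has conditional probability less than $1$ given $\Fc_1$. So the event is null. For almost every $s$ there is an $R$ with $\Pb(\Tc'\cap\mathcal E_R\mid\alg s)>0$. By Lemma \ref{lem:indep}(a), $|\phi|/M(s)$ is therefore a.s. bounded by a finite $\alg s$-measurable function.

It remains to see that $M(s)$ is a.s. finite. Otherwise choose a set $\Sc'$ of positive measure on which $M(s)$ is infinite and $\phi/M(s)$ is bounded. Divide \eqref{system} by $M(s)$ and take standard parts on $\Sc'\cap\Tc'$. The terms in $\psi,\beta$ disappear. By Lemma \ref{lem:var}, a further subtraction of type (T2) makes $\phi/M(s)$ a.s. infinitesimal on $\Sc'$. By linear independence, $\alpha/M(s)$ is then infinitesimal too. This contradicts the minimality of $M(s)$.
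\end{proof}

\begin{proposition}\label{prop:rigid}
Every solution agrees exactly with some trivial solution, in the entries $\phi(s,y_1)$, $\psi(t,y_1)$, $\alpha(s)$, $\beta(t)$, with probability at least $0.99$.
\end{proposition}
\begin{proof}
Fix a real $0<\varepsilon<0.01$ with $2mC_0\sqrt\varepsilon<1$. Let $M\in{}^*\Rb$ be least such that, after subtracting a trivial solution, all four entries have size $\le M$ with internal probability $\ge1-\varepsilon$. The minimum exists, since for each $B$ it is the least of finitely many distances to linear subspaces. We must show that $M=0$. If not, make the subtraction and rescale so that $M=1$.

Let $\Sc'$ be the set of $s$ with $|\alpha(s)|\le1$ and $\Pb(|\phi(s,y_1)|>1\mid s)\le\sqrt\varepsilon$, and define $\Tc'$ likewise. Both have measure $>4/5$. Choose $R$ and shrink $\Tc'$, keeping its measure positive, so that $\Pb(\mathcal E_R\mid\alg t)\ge4/5$ on $\Tc'$. Let $\gamma(y)$ be a median of $\phi(s,y)$ given $y_1=y$ and $s\in\Sc'$. Consider the events
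\[
 \mathcal A=\Tc'\cap\{\psi(t,y_1)>\gamma(y_1)+2m+2R\},\qquad
 \mathcal A'=\Sc'\cap\mathcal E_R\cap\{\phi(s,y_1)\le\gamma(y_1)\}.
\]
On $\mathcal A\cap\mathcal A'\in\Fc_1$, equation \eqref{system} forces some $|\phi(s,y_i)|$ or $|\psi(t,y_i)|$ with $i\ge2$ to exceed $1$. This has conditional probability at most $2mC_0\sqrt\varepsilon<1$, so $\mathcal A\cap\mathcal A'$ is null. But by Lemma \ref{lem:indep}(a) and (b), $\Pb(\mathcal A'\mid\alg{t,y_1})\ge2/5-1/5$ on $\Tc'$. Hence $\mathcal A$ is null. The same argument applies with signs reversed, so $\psi-\gamma$ is a.s. bounded on $\Tc'$.

Subtract the solution of type (T1) given by $\gamma$. Apply Lemma \ref{lem:bound}, and then its mirror image. Now $\phi,\alpha$ and $\psi,\beta$ are bounded on increasing sets which exhaust $\Sc$ and $\Tc$ up to null sets. Apply Lemma \ref{lem:var} on these sets. The resulting functions of $y_1$ differ by affine functions of $x_1$, so one of them serves for all. After subtracting finite solutions of types (T1) and (T2), $\phi$ and $\psi$ are a.s. infinitesimal. By Lemma \ref{lem:arch}, so are $\alpha$ and $\beta$ after a subtraction of type (T3). This contradicts $M=1$.
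\end{proof}

\subsection{Reciprocity Laws Revisited}\label{sub:laws}
We first use the families $\Tc_1$ and $\Tc_2$ to pass from random curves to a given one.

\begin{lemma}\label{lem:units}
After subtracting a Weil law, a reciprocity law $\lambda$ vanishes on $\Oc_{k(D)}^\times$ for every horizontal curve $D$.
\end{lemma}
\begin{proof}
For a reduced effective horizontal divisor $D$, let $\lambda_D$ denote the sum over its components. It suffices to show that $\lambda_D(b)=0$ for every unit $b$ on the normalization of $D$ with $\Nm b=1$. Replacing $b$ by a power, we may assume $b\in\Oc(D)^\times$. Choose $f$ as in Lemma \ref{lem:hor}(b). Let $Z$ be the support of $\dv f$, and let $a$ be $b$ on $D$ and $1$ elsewhere.

Apply Proposition \ref{prop:rigid} to Example \ref{ex:law}. For some $B$ we obtain real numbers $c_v$, and sections $t'\in\Tc_1$, $t''\in\Tc_2$ with reduced horizontal divisors, on each of which $\beta_\tau-c_v$ is independent of $\tau$. Subtract the Weil law of $\sum c_v\log|\cdot|_v$, which does not change $\lambda_D(b)$. Since $f$ is a unit on $X_{t'}$ and $X_{t''}$, the product formula now gives $\lambda_{X_{t'}}(f)=\lambda_{X_{t''}}(f)=0$. As $t''/t'=a$ on $Z$, the law applied to $\{f,t''/t'\}$ reads $k\lambda_D(b)=0$.
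\end{proof}

\begin{theorem}\label{thm:laws}
Every reciprocity law is the sum of a Weil law and a Parshin law. Consequently the kernel of $\Nm\colon SK_1(X)\to\Oc_K^\times$ is torsion.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:units} we may assume that $\lambda_D=\sum_\Pf\phi(\Pf)\,i_\Pf$ on each horizontal curve. Here $i_\Pf=[k(\Pf):k(x)]v_\Pf$, and $x\in X$ is the centre of $\Pf$. The primes with centre $x$ are the branches of $D$ in $R=\widehat\Oc_{X,x}$. We show that $\phi(\Pf)$ depends only on $x$.

Let $D_1\ne D_2$ be horizontal curves through $x$, and let $z\in R$ be irreducible and define no branch of either. We claim that the average
\begin{equation}\label{average}
 \sum\phi(\Pf)\,i_\Pf(z)\Big/\sum i_\Pf(z)
\end{equation}
over the branches of $D_j$ at $x$ is the same for $j=1,2$. By Lemma \ref{lem:hor}(b) there is an $f$ with horizontal divisor, equal near $x$ to $k_1D_1-k_2D_2$, where $k_1(D_1\cdot z)=k_2(D_2\cdot z)>0$. Then $f$ is a unit in the normalization of $R/z$. The residue field is finite, so after passing to a power $f$ is a unit of $R/z$. Thus $f=f_1/f_2$, with $f_j$ a local equation of $k_jD_j$ and $f_1\in f_2R^\times+zR$.

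By Lemma \ref{lem:hor}(a), choose an effective horizontal divisor $Z$ which contains the support of $\dv f$, is defined by $f_1f_2$ near $x$, and meets each vertical curve away from $x$. Let $k=|\Pic Z|$. The Cartier divisor on $(k+1)Z$ given by $z^k$ at $x$, and by $1$ elsewhere, is the divisor of a function $b$. Choose sections $t,t'$ of a sufficiently ample bundle, with $t'$ nowhere zero on $Z$ and $t=bt'$ on $(k+1)Z$. Both have horizontal divisors. If $\omega$ is the valuation of a branch of $X_t$ at $x$, then $k\omega(z)\ge(k+1)\omega(f_2)$. So $\omega(z)>\omega(f_2)$ and $\omega(f)=0$. Hence $f$ is a unit on the normalization of every component of $X_t$ and $X_{t'}$. The law applied to $\{f,t/t'\}$ now proves the claim.

Let $z_1$ be the equation of a branch $\Pf$ of $D_1$, and let $p$ be the residue characteristic. Since $R$ is compact, $z=z_1+p^i$ is irreducible for large $i$. As $i\to\infty$, the average \eqref{average} for $D_1$ tends to $\phi(\Pf)$. Take $D_2$ regular at $x$. Then $\phi(\Pf)$ equals the value on the only branch of $D_2$, and so depends only on $x$.

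After subtracting a Parshin law, $\lambda$ therefore vanishes on all horizontal curves. Let $D$ be a vertical curve over $p$, and let $b\in k(D)^\times$. Choose $f\in F^\times$ restricting to $b$ on $D$ and to $1$ on the other curves over $p$. The tame symbols of $\{p,f\}$ on vertical curves over other primes are torsion, so $\lambda_D(b)=0$.

Finally, every homomorphism $SK_1(X)\to\Rb$ extends to a reciprocity law, and hence factors through $\Nm$.
\end{proof}

\subsection{Comparison with Galois Cohomology}\label{sub:compare}
For the next two propositions, let $K$ be totally imaginary and $V=H^1(C_{\overline K},\Qb_\ell)$. Assume that $C$ has a rational point $o$, and that the fibres of $X$ are reduced, with smooth geometrically connected components crossing normally at rational points. Let $\pi\colon U\to\Spec\Oc_{K,S}$ be as in Theorem \ref{thm:cited}. The base has $\ell$-cohomological dimension two, so the Leray spectral sequence gives
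\begin{equation}\label{leray}
 H^2\big(G_S(K),H^1(C_{\overline K},\Zb_\ell(2))\big)=\ker\big(\pi_*\colon H^3(U,\Zb_\ell(2))\to H^1(G_S(K),\Zb_\ell(1))\big),
\end{equation}
and likewise over each $K_v$. All these $\Zb_\ell$-modules are finitely generated.

\begin{proposition}\label{prop:sha}
We have $\Sha^2(V(2))=0$, and hence $\Sha^1(V)=0$.
\end{proposition}
\begin{proof}
In the exact sequence $SK_1(X)\to SK_1(U)\to\bigoplus_vCH_0(X_v)$, where $v$ runs over the finite places in $S$, each summand has rank one. By Theorem \ref{thm:laws}, the rank of $SK_1(U)$ is at most that of $\Oc_{K,S}^\times$. So $SK_1(U)$ is the sum of $o_*\Oc_{K,S}^\times$ and a torsion group.

Let $c$ be an element of \eqref{leray} which vanishes over $K_v$ for $v\in S$. It also vanishes for $v\notin S$, since finite fields have cohomological dimension one. By Theorem \ref{thm:cited}(c) and (a), its reduction modulo $q$ lies in $H^3(U,\Zb/q(2))$. This group is an extension of $CH_0(U)[q]$ by $SK_1(U)/q$. Put $h=|CH_0(U)|$. Letting $q$ grow, we see that $hc$ lies in the closure of the image of $SK_1(U)$ in $H^3(U,\Zb_\ell(2))$. Thus $hc=o_*b$ up to torsion, for some $b\in H^1(G_S(K),\Zb_\ell(1))$. As $\pi_*c=0$ and $\pi_*o_*=1$, both $b$ and $c$ are torsion.
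\end{proof}

\begin{proposition}\label{prop:local}
We have $H^1_f(K,V)=\Sha^1(V)$.
\end{proposition}
\begin{proof}
For a finite place $v$, let $b_v$ be the first Betti number of the dual graph of $X_v$. Let $\chi_v\in H^1(K_v,\Zb_\ell)$ be the unramified character sending Frobenius to $1$. By Raynaud's uniformization, $V$ has a filtration over $K_v$ whose graded pieces are, from the bottom, $V_0=\Qb_\ell^{b_v}$, the $H^1$ of an abelian variety with good reduction, and $\Qb_\ell(-1)^{b_v}$. The last two have no invariants, by the weights of Frobenius (the crystalline Frobenius if $v\mid\ell$). So $H^0(K_v,V)=V_0$, and $H^1(K_v,V_0)$ injects into $H^1(K_v,V)$. For $v\mid\ell$ we have $D_{\mathrm{dR}}(V)=\mathrm{Fil}^0$. Counting dimensions and using local duality, we find
\[
 H^1_f(K_v,V)=\chi_v\cup H^0(K_v,V),\qquad \dim H^2(K_v,V(2))=b_v.
\]

A loop in the dual graph of $X_v$ puts a divisor of degree zero, supported at the nodes, on each component. A multiple of these divisors is principal. This gives a cycle of norm $1$ in the middle of \eqref{gersten}, and by Theorem \ref{thm:laws} a further multiple is $T\xi$ for some $\xi\in K_2(F)$. Let $\xi_1,\dots,\xi_b$, with $b=\sum b_v$, arise from bases of all the loop spaces. By Theorem \ref{thm:cited}(a) they define classes in $H^2(U,\Zb_\ell(2))$. These are killed by $\pi_*$, as $H^0(K,\Zb_\ell(1))=0$, so they have images $\bar\xi_i\in H^1(G_S(K),V(2))$.

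By Theorem \ref{thm:cited}(d), the residues of $\chi_v\cup\xi_i$ modulo $q$ are Brauer classes whose local invariants are given by the divisors of the $T_D\xi_i$. They therefore recover the chosen multiples of the loops modulo $q$. It follows that the elements $(\chi_v\cup\bar\xi_i)_v$ are linearly independent, and so form a basis of $\bigoplus_vH^2(K_v,V(2))$.

Now let $c\in H^1_f(K,V)$, with localizations $\chi_v\cup\gamma_v$. The invariants of $c\cup\bar\xi_i$ sum to zero, so $\sum_v\langle\gamma_v,\chi_v\cup\bar\xi_i\rangle=0$ for all $i$. By local duality every $\gamma_v$ vanishes.
\end{proof}

We return to an arbitrary number field $K$, and to the notation of the Introduction.

\begin{theorem}\label{thm:bk}
For every abelian variety $A$ over a number field $K$ and every prime $\ell$,
\[
 H^1_f(K,V)=0,\qquad \Sha^2(V(2))=0,\qquad \dim H^1_f(K,V(2))=[K:\Qb]\dim A.
\]
\end{theorem}
\begin{proof}
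Since $A$ is a quotient of a Jacobian, $V$ is a summand of $H^1(C_{\overline K},\Qb_\ell)$ for some $C$. Restriction to a finite extension is injective on $H^1_f$. By semistable reduction, the first assertion thus follows from Propositions \ref{prop:sha} and \ref{prop:local}. The second follows by duality, because $\Sha^1(V)\subset H^1_f(K,V)$. Neither $V$ nor $V(2)$ has global invariants. So the Poitou--Tate formula for Selmer groups \cite[II.2.2]{FPR} reads
\[
 \dim H^1_f(K,V(2))-\dim H^1_f(K,V)=\sum_{v\mid\ell}\dim_{\Qb_\ell}D_{\mathrm{dR}}(V(2))/\mathrm{Fil}^0-\sum_{v\mid\infty}\dim H^0(K_v,V(2)).
\]
The two sums are $2[K:\Qb]\dim A$ and $[K:\Qb]\dim A$.
\end{proof}

\begin{theorem}\label{thm:wl}
The weak Leopoldt conjecture \eqref{wl} holds for every abelian variety $A$ over a number field $K$ and every prime $\ell$. Moreover $H^2(G_S(K),V(j))=0$ for all but finitely many $j\in\Zb$.
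\end{theorem}
\begin{proof}
By restriction and corestriction we may assume $\mu_{2\ell}\subset K$. Choose a stable lattice $V^\circ\subset V$, and put $\mathbf H=\varprojlim_rH^2(G_S(K_r),V^\circ)$. This is a finitely generated module over $\Zb_\ell[[\operatorname{Gal}(K_\infty/K)]]$. The cohomological dimension is two and $\mu_{\ell^\infty}\subset K_\infty$, so
\[
 H^2(G_S(K_r),V^\circ(j))=\mathbf H(j)_{\operatorname{Gal}(K_\infty/K_r)}.
\]
By Theorem \ref{thm:bk} over $K_r$ and local duality, the rank of this group for $j=2$ is at most $\dim V$ times the number of finite places of $K_r$ above $S$. That number is bounded, since no finite place splits completely in $K_\infty$. Hence $\mathbf H$ is a torsion module. The coinvariants of any twist of a torsion module have bounded rank, and for $r=0$ they are finite for all but finitely many twists.
\end{proof}

\begin{corollary}
The kernel of $A(K_r)\otimes\Qb_\ell\to\bigoplus_{v\mid\ell}H^1_f(K_{r,v},V(1))$ has bounded dimension. In particular $\rk A(K_r)\le[K_r:\Qb]\dim A+O(1)$.
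\end{corollary}
\begin{proof}
Kummer classes vanish rationally at places not above $\ell$. So the kernel lies in $\Sha^1(V(1))$ over $K_r$, which is dual to a subspace of $H^2(G_S(K_r),V(1))$. The target has dimension $[K_r:\Qb]\dim A$.
\end{proof}

\section{Appendix}
In this appendix we prove Proposition \ref{prop:count}. Put $\Ls=\log B$; we may assume $W\le\log\Ls$. The word ``most'' means with probability $1-o(1)$. Exponents in bounds $B^{O(1)}$ never depend on $m$, while those in bounds $\Ls^{O(1)}$ may. For $s\in\Sc$ write $O=\Oc(X_s)$ and $E=O\otimes\Qb$, and let $\Yc_s$ be the set of points of $\Yc\cap X_s$ at which $X_s$ is \'etale over $\Oc_K$.

Most $s$ have the following properties.
\begin{enumerate}
\item[(S1)] $E$ is a field whose Galois closure over $K$ has group $S_d$. The zeros of $s$ on $\Sigma$ have distance $\ge1/\Ls$ from each other and from $Z\cup X_e$, and $\|s\|\ge B/\Ls$ at each zero of $e$.
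\item[(S2)] Over each prime $\pf\nmid W$ of $K$, the scheme $X_s$ has an \'etale point outside $Z$.
\end{enumerate}
For (S1), the monodromy group of hyperplane sections is $S_d$, and thin sets have density zero \cite[Chapter 13]{Se}. For (S2), the sections with no simple zero outside $Z$ have codimension at least $d/2-g\ge2$. Ekedahl's sieve (\cite{Ek}, \cite[Lemma 5.1]{Po}) states that the integer points which reduce into a fixed subscheme of generic codimension $\ge2$, modulo some prime $p>w$, have upper density tending to $0$ as $w\to\infty$. The congruence modulo $W$ is harmless, since the primes up to any fixed bound can be counted directly.

For such $s$, the scheme $X_s$ is a horizontal curve. Computing on $X_e$ and on $Z$, we find $|O/(e)|=B^\delta\Ls^{O(1)}$ and $|O/I_Z|\le B^{O(1)}$, where $I_Z$ is the ideal of $Z$. The lattice $e^{-n}\Gamma(\Lc^n)|_{X_s}$ contains $O$ with index $|O/(e)|^n$, and has generators of length $\le\Ls^{O(1)}$. So the discriminant of $O$ is at most $B^{O(1)}$. We shall use repeatedly that an integer $\le B^{O(1)}$ has $O(1)$ prime factors exceeding $Y$.

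For a unitary Hecke character $\chi$, let $|\chi|$ be the size of its archimedean parameters, and let $Q(\chi)$ be $1+|\chi|$ times the norm of its conductor. If $\chi$ is a character of $E$, put
\[
 \Pi_s(\chi)=\sum_{y\in\Yc_s}\chi(y)\frac{\log p(y)}{p(y)}\ll\Ls.
\]
We say that $\chi$ \emph{comes from} $K$ if $\chi=\chi_0\circ\Nm_{E/K}$.

\begin{lemma}\label{lem:char}
Given $C_1$, there is an $\eta>0$ such that most $s$ satisfy the following.
\begin{enumerate}
\item[(a)] If $\chi$ does not come from $K$ and $Q(\chi)\le B^{C_1}$, then $|\Pi_s(\chi)|\le Y^{-\eta}$.
\item[(b)] If $H$ is fixed and $Q(\chi_0)\le\Ls^H$, then $\Pi_s(\chi_0\circ\Nm)=O(\Ls^{-H})$. The exception is $\chi_0(\pf)=\Nm\pf^{-i\tau}$, where one must add the main term $\int_{\log Y}^{2\log Y}e^{-i\tau z}dz$.
\end{enumerate}
\end{lemma}
\begin{proof}
(b) For the corresponding sum $\Pi(\chi_0)$ over primes of $K$, this is the Siegel--Walfisz theorem for Hecke characters \cite{Mi}. By \eqref{four} and Weil's bound, $\Pi_s(\chi_0\circ\Nm)-\Pi(\chi_0)$ has second moment $O(Y^{-1/2})$ over the $s$ satisfying (S1) and (S2). The characters with $Q(\chi_0)\le\exp\sqrt\Ls$ are approximated on our primes, to within $\exp(-\sqrt\Ls)$, by a set of $B^{o(1)}$ characters. Apply Chebyshev's inequality to each of these.

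(a) First, a given field is the Galois closure of $E$ with probability $O(B^{-1/6})$, uniformly in the field. Indeed, modulo a large prime $\pf$, each of the events ``$s$ has simple zeros, all rational'' and ``$s$ has simple zeros, not all rational'' has probability $\gg1$, by Lang--Weil. For each $\pf$ the given field excludes one of them. For $\Nm\pf\le B^{1/5}$ and $\pf\nmid W$, these events are pairwise independent up to $O(B^{-1/2})$, and Chebyshev's inequality gives the bound.

So if (a) fails for a positive proportion of $s$, we can choose $\lfloor Y\rfloor$ offending pairs $(E_i,\chi_i)$ with distinct Galois closures. We claim that for $i\ne j$ the algebra $E_i\otimes_KE_j$ is a field, on which $\chi_{ij}=(\chi_i\circ\Nm)(\bar\chi_j\circ\Nm)$ is not a power of the norm. Let $\mathsf G$ be the Weil group of $K$, let $\mathsf H$ be that of $E_i$, and let $\mathsf N$ be that of the Galois closure of $E_j$. Then $\mathsf N$ acts on $\mathsf G/\mathsf H$ through a non-trivial normal subgroup of $S_d$, which contains $A_d$. So $\mathsf G=\mathsf H\mathsf N$, and $\mathsf H\cap\mathsf N$ normally generates $\mathsf N$. If $\chi_{ij}$ were a power of the norm, then $\chi_i|_{\mathsf H\cap\mathsf N}$ would extend to a character $\chi'$ of $\mathsf N$. This extension is unique, hence $\mathsf H$-invariant. Then $hh'\mapsto\chi_i(h)\chi'(h')$ extends $\chi_i$ to $\mathsf G$, and $\chi_i$ comes from $K$. This proves the claim.

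Let $a_i(\pf)$ be the sum of $\chi_i$ over the primes of relative degree one above $\pf$. Extend $a_i$ multiplicatively to squarefree ideals, and by zero to the others. For $i\ne j$ the series $\sum a_i(\nf)\bar a_j(\nf)\Nm\nf^{-z}$ is the entire function $L(z,\chi_{ij})$, times an Euler product which is holomorphic and at most $B^{O(1)}$ for $\Re z\ge3/4$. The convexity bound and a shift of contour give
\[
 \Xi_{ij}:=\sum_\nf a_i(\nf)\bar a_j(\nf)e^{-\Nm\nf/P'}\ll B^{C_2}P'^{\,3/4}\qquad(i\ne j,\ P'\ge1).
\]
Choose $k$ with $Y^{k/4}\ge B^{C_2}Y$, and put $\eta=1/(8k)$. There are $R\gg Y/\Ls$ indices $i$ and one dyadic range $P<p\le2P$, with $Y\le P\le Y^2$, whose contribution to $\sum a_i(\pf)\log p/p$ has size $\ge Y^{-2\eta}$. Take $k$-th powers and put $P'=(2P)^k$. Repeated primes contribute $\Ls^{O(1)}/Y$, so
\[
 \Big|\sum_{\Nm\nf\le P'}b(\nf)a_i(\nf)\Big|\gg Y^{-1/4},
\]
where $b(\nf)\ll\Ls^k/P'$ is independent of $i$. Sum over $i$ with suitable phases and apply Cauchy--Schwarz in $\nf$. Since $\Xi_{ii}\le P'\Ls^{O(1)}$, we get
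\[
 R^2Y^{-1/2}\ll\frac{\Ls^{2k}}{P'}\sum_{i,j}|\Xi_{ij}|\le\Ls^{O(1)}(R+R^2/Y),
\]
which is false for large $B$.
\end{proof}

We call $s$ \emph{good} if it satisfies (S1), (S2) and Lemma \ref{lem:char}, for a constant $C_1$ chosen below. Let $s$ be good, let $y_1\ne y_2$ lie in $\Yc_s$, and let $I\subset E$ be the invertible ideal $e^{-n}H^0(X_s,\Lc^n(-y_1-y_2))$. For $b\in I$ put
\[
 r(b)=\sum\log p_3\cdots\log p_m,
\]
the sum being over $y_3,\dots,y_m\in\Yc_s$ with $bO=y_3\cdots y_mI$. Put $\varrho=(\log Y)^{m-3}\rho_{m-2}(\frac{3m}2-x_1-x_2)$.

For an ideal $\qf\subset O$ let $U_\qf=\ker(\widehat O^\times\to(O/\qf)^\times)$ and $\Sf(\qf)=|O/\qf|/|(O/\qf)^\times|$. Call $\qf$ \emph{admissible} if $|O/\qf|\le B^{O(1)}$, and if every $\chi_0$ with $\chi_0\circ\Nm$ trivial on $U_\qf$ has conductor of norm $\le\Ls^{O(1)}$. Call a smooth function $\Phi\ge0$ on $E\otimes\Rb$ \emph{moderate} if its support has radius $\le\Ls^{O(1)}$ and its derivatives of order $k$ are $\ll_k\Ls^{O(k+1)}$. Fix a smooth cutoff $0\le\theta\le1$ with such derivative bounds. It is to vanish where some coordinate has size $\le\Ls^{-2}$, and to equal $1$ where all have size $\ge2\Ls^{-2}$.

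\begin{lemma}\label{lem:equi}
Let $m$ be large. There is a number $0<h_s\le\Ls^{O(1)}$, depending only on $s$, with the following property. For admissible $\qf$, moderate $\Phi$, a generator $b_0$ of $I/\qf I$ and fixed $H$,
\[
 \frac{h_s}{\Sf(\qf)}\,\frac{\covol(\qf I)}{B'^{\,\delta}}\sum_{b\equiv b_0}(\Phi\theta)(b/B')\,r(b)=(1+o(1))\,\varrho\int\Phi\theta+O(\Ls^{-H}).
\]
\end{lemma}
\begin{proof}
Give $(E\otimes\Rb)^\times$ the measure $d\xi/\Nm\xi$ and give $U_\qf$ volume one. Let $\mathsf v(\qf)$ be the resulting volume of the norm one id\`ele class group. Then $\mathsf v(\qf)=|(O/\qf)^\times|\,\mathsf v(O)$. Put $h_s=\mathsf v(O)/\covol(O)$. By the class number formula, $h_s\ll\operatorname{res}_{z=1}\zeta_E(z)\prod_y(1-\Nm y^{-1})^{-1}$, with $y$ running over the singular points of $X_s$. Both factors are at most $\Ls^{O(1)}$.

For given $y_3,\dots,y_m$ prime to $\qf$, the conditions on $b$ say that it lies in one coset of $U_\qf$ in the finite id\`eles. We also have $p_3\cdots p_m=\Nm b/\Nm I$. Fourier inversion on $\mathbb A_E^\times/E^\times U_\qf$ therefore turns the left side into
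\[
 \int\epsilon(\chi)\,\widehat\Phi(\chi)\,\Pi_s(\chi)^{m-2}\,d\chi,\qquad\widehat\Phi(\chi)=\int\Phi\theta\,\chi_\infty\,d\xi.
\]
Here $|\epsilon(\chi)|=1$, and $d\chi$ is $d\tau/2\pi$ on each line $\chi|\cdot|^{i\tau}$. The points dividing $\qf$ are omitted from $\Pi_s$, which changes it by $O(\Ls/Y)$. The function $\widehat\Phi$ is at most $\Ls^{O(1)}$, and it decays faster than any power beyond $|\chi|=\Ls^{O(1)}$.

For $R\ge1$, the set $|\chi|\le R$ has measure $\ll\mathsf v(\qf)R^\delta\le B^{O(1)}R^\delta$. To see this, apply Fourier inversion to a positive definite bump of radius $c/R$ around $1$, whose support contains no other unit if $c$ is small. All conductors which occur are at most $B^{O(1)}$. We choose $C_1$ so that Lemma \ref{lem:char}(a) covers $|\chi|\le B$. The characters not coming from $K$ then contribute $B^{O(1)}Y^{-\eta(m-2)}+O(B^{-1})$, which is $O(B^{-1})$ for large $m$.

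By admissibility, the characters coming from $K$ with $|\chi|\le R$ have measure $\le(\Ls R)^{O(1)}$. By Lemma \ref{lem:char}(b), only the main term for the powers of the norm survives, up to $O(\Ls^{-H})$. It gives
\[
 (\log Y)^{m-3}\int(\Phi\theta)(\xi)\,\rho_{m-2}\Big(\frac{\log(B'^{\,\delta}\Nm\xi/\Nm I)}{\log Y}\Big)\,d\xi.
\]
As $\Nm I=p_1p_2|O/(e)|^{-n}$, the argument of $\rho_{m-2}$ is $\frac{3m}2-x_1-x_2+o(1)$ on the support.
\end{proof}

Fix $j\in\{0,1,2\}$, and let $\Eb_t$ denote the mean over $t\in\Tc_j$ conditioned to vanish at $y_1,y_2$. Put $\qf_j=WI_{Z_j}O$, and
\[
 \Lambda_s(t)=\frac{h_s}{\Sf(\qf_j)\,\varrho}\,\theta(b/B')\,r(b),\qquad b=(t/e^n)|_{X_s}.
\]
We set $\Lambda_s=0$ unless $s$ is good and $y_1,y_2\in\Yc_s$. Then $\Lambda_s\le\Ls^{C_3}$ for some $C_3$. Let $J=\lceil\Ls^{C_3+1}\rceil$.

To estimate correlations we let $s$ move in pencils. Let $u\in\Gamma(\Lc)$ with $\|u\|\le B/J^2$, and put $R_u=|O/(u)|$. Call $(s,u)$ \emph{good} if $s$ is good and
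\begin{enumerate}
\item[(U1)] over each $\pf\nmid W$, the curve $X_s$ has an \'etale point outside $Z\cup X_u$;
\item[(U2)] $\|u\|\ge B/(J^2\Ls)$ at each zero of $s$ on $\Sigma$;
\item[(U3)] the part $R_W$ of $R_u$ supported on primes $\le w$ is at most $\Ls$, and $\sum_{p\mid R_u,\,p>w}1/p\le w^{-1/2}$.
\end{enumerate}
Most pairs are good. For (U1) use Ekedahl's sieve again, and (U2) is clear. For (U3), $R_u$ is the absolute value of the resultant, a fixed non-zero polynomial in $(s,u)$. So $R_W$ is bounded in probability for fixed $w$, and $p\mid R_u$ has probability $O(1/p)$ for $w<p\le B^{1/2}$.

\begin{lemma}\label{lem:moments}
Let $s$ be good and $y_1,y_2\in\Yc_s$. Then $\Eb_t\Lambda_s=1+o(1)$. If $(s,u)$ is good, $u$ vanishes at $y_1,y_2$, and $s'=s+iWu$ with $0<|i|<J$, then
\[
 \Eb_t[\Lambda_s\Lambda_{s'}]\le(1+o(1))\prod_{p\mid i,\ p>w}(1-1/p)^{-\delta}.
\]
\end{lemma}
\begin{proof}
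Let $\qf=\qf_j\cdot(s')\cdot(y_1y_2)^{-1}$. It contains $iW^2I_Z\cdot(u)$ and has index $\le B^{O(1)}$. Suppose that $\chi_0\circ\Nm$ is trivial on $U_\qf$. At $\pf\nmid W$, the point given by (U1) shows that the conductor of $\chi_0$ divides $i$. At $\pf\mid W$, the curve $X_s$ misses $Z$, and $\chi_0$ kills the $d$-th powers of the units $\equiv1$ modulo $iW^2R_u$. So the conductor divides $d\,iW^4R_W$, and $\qf$ is admissible. In the same way (S2) shows that $\qf_j$ is admissible.

By our choice of $n$, sections of $\Lc^n(-Z_j)$ on $X_s$ or on $X_{ss'}$ lift to $X$. The kernels of restriction have generators of length $\le B^{O(1)}$, while $B'$ exceeds any given power of $B$ once $m$ is large. We may thus replace sums over cosets of these kernels by integrals, with errors $O(B^{-1})$ in the means below. It follows that $b$ runs through a coset of $\qf_jI$, with weight proportional to $\Phi(b/B')$, where $\Phi$ is the density of the image of $\varpi\,dt$. This coset generates $I/\qf_jI$, because $t_j$ has no zero on $Z\cup X_e$ and $s\equiv e$ modulo $W$.

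Evaluation of sections at the zeros of $s$ has a right inverse of norm $\le\Ls^{O(1)}$, by (S1) and {\L}ojasiewicz's inequality. So $\Phi$ is moderate. Also $\int\Phi\theta=1-o(1)$, since each evaluation has norm $\gg1/\Ls$. Lemma \ref{lem:equi} gives the first assertion.

For the second we may assume $\Lambda_{s'}\ne0$. By (U2), the zeros of $s$ and $s'$ have distance $\ge\Ls^{-O(1)}$. So the pair of restrictions $(b,b')$ again runs through a lattice coset with a moderate weight. For fixed $b'$, the section $t$ varies by $Ws'\Gamma(\Lc^{n-1}(-Z_j))$, and $b$ runs through a coset of $\qf I$. If this coset does not generate $I/\qf I$, then $r(b)=0$ unless $b\in yI$ for one of the $O(1)$ points $y\in\Yc_s$ dividing $\qf$. This has probability $O(1/Y)$ and is negligible. On the other cosets we apply Lemma \ref{lem:equi} and use $\theta\le1$. Summing over $b'$ gives
\[
 \Eb_t[\Lambda_s\Lambda_{s'}]\le(1+o(1))\frac{\Sf(\qf)}{\Sf(\qf_j)}\,\Eb_t\Lambda_{s'}+o(1).
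\]
The points dividing $\qf$ but not $\qf_j$ lie over primes $p>w$ dividing $iR_u$. Now use (U3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Give a split tuple with good $s$ and $t\in\Tc_j$ the weight
\[
 \Pb(s)\,\Pb(t)\,\frac{h_s\,\theta(b/B')}{\Sf(\qf_j)}\,\frac{\log p_1\cdots\log p_m}{(\log Y)^{m-1}\rho_m(3m/2)}.
\]
This is symmetric in the $y_i$. The tuples with $y_1=y_2$ have mass $\le\Ls^{O(1)}\sum_yp(y)^{-3}=o(1)$. By \eqref{four}, the others project to $(1+o(1))\kappa\Lambda_s(t)\nu$. Let $\Eb_s$ be the mean over $s$ vanishing at $y_1,y_2$. It suffices to prove that
\begin{equation}\label{goal}
 \Eb_t\big|\Eb_s\,\Theta(s,y_1,y_2)(\Lambda_s(t)-1)\big|=o(1)
\end{equation}
on average for $\mu\otimes\mu$. The case $\Theta=1$ then shows that the total mass is $1+o(1)$, and we normalize.

Draw $u$ uniformly with $\|u\|\le B/J^2$, conditioned to vanish at $y_1,y_2$. After averaging over $y_1,y_2$, the law of $(s,u)$ has density $\ll|\Yc\cap X_s\cap X_u|^2$ with respect to the unconditioned law. This is $O(1)$ if the resultant is non-zero. The other pairs have unconditioned probability $O(B^{-1/2})$ and density $O(Y^8)$. So $(s,u)$ is still good with probability $1-o(1)$. Also $y_1,y_2\in\Yc_s$ with probability $1-O(1/Y)$.

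For $1\le i\le J$ put $s_i=s+iWu$. Since $\|iWu\|=o(B)$, the laws of $(s_i,u)$ and $(s,u)$ differ by $o(1)$ in total variation. Let $f_i=\Theta(s_i,y_1,y_2)$ if $(s_i,u)$ is good and $y_1,y_2\in\Yc_{s_i}$, and let $f_i=0$ otherwise. As $\Eb_t|\Lambda_s-1|\le3$ for every $s$, the average of the left side of \eqref{goal} is at most $o(1)$ plus the average of $\Eb_t|J^{-1}\sum_if_i(\Lambda_{s_i}-1)|$. By Lemma \ref{lem:moments},
\[
 \Eb_t\Big|\frac1J\sum_if_i(\Lambda_{s_i}-1)\Big|^2\le\frac{2\Ls^{C_3}}J+\frac1{J^2}\sum_{i\ne i'}\Big((1+o(1))\prod_{p\mid i-i',\ p>w}(1-1/p)^{-\delta}-1\Big)+o(1).
\]
The mean of the product is at most $\prod_{p>w}(1+O(p^{-2}))=1+o(1)$. This proves \eqref{goal}.
\end{proof}

\end{document}
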